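\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Hy}{\mathbf H}
\newcommand{\G}{\mathrm G}
\newcommand{\bG}{\overline{\G}}
\newcommand{\D}{\mathcal D}
\newcommand{\bs}{\backslash}

\begin{document}
\title[The smallest compact arithmetic hyperbolic orbifolds]{Rational skew-Hermitian forms and the smallest compact arithmetic hyperbolic orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the compact arithmetic hyperbolic orbifold of smallest volume in
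each odd dimension $n\ge13$. It is defined over $\Q$, by a skew-Hermitian form
over the quaternion algebra of discriminant $6$. It is smaller than the orbifold
over $\Q(\sqrt5)$ that has been accepted as the minimum. The proof uses
Bruhat--Tits theory and Prasad's volume formula.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Hy^n$ for hyperbolic space of dimension $n$ and curvature $-1$, and
$\Isom^+(\Hy^n)$ for its group of orientation-preserving isometries. A problem
going back to Siegel \cite{Siegel} asks for the quotients of $\Hy^n$ of smallest
volume. It has a compact and a non-compact version. For arithmetic quotients of
even dimension both were treated by Belolipetsky \cite{Bel}. In this article
$n=2r-1\ge5$ is odd, and we put
\[
 \beta_r=2^{2-r}\prod_{j=1}^{r-1}\frac{(2j-1)!}{(2\pi)^{2j}}\,\zeta(2j)
 =2\prod_{j=1}^{r-1}\frac{|B_{2j}|}{8j},
\]
where the $B_{2j}$ are the Bernoulli numbers. We write $\chi_a$ for the
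quadratic character of discriminant $a$. Belolipetsky and Emery solved the
non-compact problem as follows.

\setcounter{theorem}{-1}
\begin{theorem}[\cite{BE}]\label{thm:noncompact}
The smallest non-compact orientable arithmetic hyperbolic $n$-orbifold
$\Delta_n\bs\Hy^n$ has volume
\begin{align*}
 \beta_r\,\zeta(r) &\qquad\text{if } n\equiv1 \bmod 8;\\
 \tfrac16(2^r-1)(2^{r-1}-1)\,\beta_r\,\zeta(r) &\qquad\text{if } n\equiv5\bmod 8;\\
 \tfrac12\,3^{r-1/2}\,\beta_r\,L(r,\chi_{-3}) &\qquad\text{if } n\equiv3\bmod4.
\end{align*}
\end{theorem}

For $n\equiv1\bmod8$, Emery \cite{Emery} identified $\Delta_n$ with the
projective special automorphism group of the even unimodular lattice
$\mathrm{II}_{n,1}$. His idea is to read the lattice, prime by prime, as a
hyperspecial point of a Bruhat--Tits building, so that Prasad's formula gives
its covolume.

The compact problem has also been regarded as solved. According to
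\cite[Theorem~1]{BE}, the minimum is attained over $k_0=\Q(\sqrt5)$ and equals
\begin{equation}\label{eq:nu0}
 \nu_0(n)=\frac{5^{r^2-r/2}\,11^{r-1/2}\,(r-1)!}{2^{2r-1}\pi^r}\,
 L_{\ell_0|k_0}(r)\prod_{j=1}^{r-1}\frac{(2j-1)!^2}{(2\pi)^{4j}}\,\zeta_{k_0}(2j),
\end{equation}
where $\ell_0$ is the quartic field of discriminant $-275$. We show that this
answer is wrong for every odd $n\ge13$, and we find the correct one
(Theorem~\ref{thm:main}). We are not aware of an earlier correction.

The new minimum has hyperspecial points at all primes $p\ge5$, like
$\mathrm{II}_{n,1}$, but it is twisted at $2$ and $3$ by a quaternion algebra.
A quadratic form of signature $(n,1)$ gives a compact quotient only over a field
other than $\Q$. A skew-Hermitian form over a quaternion division algebra gives
one even over $\Q$. This construction is classical (see \cite{VS}, and
\cite[\S2.1]{Stover} for its compactness). What is new is the volume of the
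smallest such quotient and its minimality.

The result is stated in \S\ref{sec:main} and proved in
\S\S\ref{sec:volume}--\ref{sec:proof}. We follow the general method of
\cite{BP,Bel,BE}, but the proof does not use the results of \cite{BE}. In
\S\ref{sec:compare} we compare with Theorem~\ref{thm:noncompact}, which is not
affected. In \S\ref{sec:low} we show that for $n\le11$ no compact orbifold
defined over $\Q$ improves on \eqref{eq:nu0}. Non-arithmetic orbifolds are not
considered.

\section{Main result}\label{sec:main}

Let $D_6$ be the quaternion algebra over $\Q$ with generators $i,j$ and relations
$i^2=-1$, $j^2=3$, $ij=-ji$. It is ramified exactly at $2$ and $3$. On $D_6^r$
consider the skew-Hermitian form
\begin{equation}\label{eq:form}
 h(x,y)=\bar x_1\,i\,y_1+\dots+\bar x_{r-1}\,i\,y_{r-1}+\bar x_r\,j\,y_r ,
\end{equation}
and let $\G_n$ be its spin group. The discriminant field of $h$ is
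$\ell_n=\Q(\sqrt3)$ for $r$ odd and $\ell_n=\Q(\sqrt{-3})$ for $r$ even.

Over $\R$ the algebra splits. Each of the first $r-1$ terms of \eqref{eq:form}
becomes the same definite binary quadratic form, and the last term becomes an
indefinite one. Hence $\G_n(\R)=\Spin(n,1)$. An isotropic vector of $h$ would
give a totally isotropic plane in $\R^{n,1}$. So $\G_n$ is anisotropic over
$\Q$, and its arithmetic subgroups are cocompact by Godement's criterion.

For $p\ge5$ the lattice $\Z[i,j]^r$ is self-dual at $p$. It defines a
hyperspecial point of the building of $\G_n(\Q_p)$, whose stabilizer we call
$P_p$. At $2$ and $3$ we take maximal parahoric subgroups $P_2$, $P_3$ whose
reductive quotients have the following types (they exist by
Lemma~\ref{lem:local}):
\[
 \SO_r(\F_4),\ \SO_r(\F_9)\quad(r\text{ odd});\qquad
 \SO_r^-(\F_4),\ \U_{r-1}(\F_3)\quad(r\text{ even}).
\]
Let $\Gamma_n$ be the normalizer in $\Isom^+(\Hy^n)$ of the image of
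$\G_n(\Q)\cap\prod_pP_p$. Finally, put
\[
 u(q)=\prod_{j=1}^{r-1}\bigl(q^j+(-1)^j\bigr),\qquad
 w(q)=\prod_{1\le j<r,\ j\text{ odd}}(q^{2j}-1).
\]

\begin{theorem}\label{thm:main}
For each odd $n=2r-1\ge13$, the quotient $\Gamma_n\bs\Hy^n$ is the unique compact
orientable arithmetic hyperbolic $n$-orbifold of smallest volume. Its volume
$\nu(n)$ equals
\begin{align}
 \tfrac18\,12^{r-1/2}\,w(2)\,w(3)\,\beta_r\,L(r,\chi_{12})
   &\qquad\text{if } n\equiv1\bmod4;\label{eq:odd}\\
 \tfrac18\,3^{r-1/2}\,w(2)\,u(3)\,\beta_r\,L(r,\chi_{-3})
   &\qquad\text{if } n\equiv3\bmod4.\label{eq:even}
\end{align}
\end{theorem}

The formulas give the covolume of $\Gamma_n$ for every odd $n\ge5$. Some
approximate values are:
\[
\begin{array}{c|cccc}
 n&11&13&15&17\\ \hline
 \nu(n)&17.6&7.7\cdot10^{4}&4.6\cdot10^{8}&2.0\cdot10^{15}\\
 \nu_0(n)&9.9&3.1\cdot10^{6}&4.6\cdot10^{14}&5.4\cdot10^{25}
\end{array}
\]
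As a check, \eqref{eq:even} gives $0.1268\ldots$ for $r=2$. This agrees with
Borel's formula \cite{Borel} for the smallest orientable $3$-orbifold attached to
the quaternion algebra over $\Q(\sqrt{-3})$ ramified above $2$ and $3$.

\section{Volume of maximal arithmetic lattices}\label{sec:volume}

An arithmetic lattice $\Gamma\subset\Isom^+(\Hy^n)$ comes from a totally real
field $k$, of degree $d$, and a simply connected $k$-group $\G$ of type
$\mathrm D_r$. This group is $\Spin(n,1)$ at one real place, called the first,
and is compact at the others. Let $Z$ be its centre and $\bG$ its adjoint group.
We postpone the trialitarian groups, which occur only for $n=7$, to
\S\ref{sec:low}.

Then $\G$ is the spin group of an orthogonal involution of $M_r(D)$, where $D$ is
a quaternion $k$-algebra split at all real places \cite{KMRT}. Let $\delta$ be
the discriminant of the involution and $\ell=k(\sqrt\delta)$. The element
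$(-1)^r\delta$ is negative at the first real place and positive at the others.
For a finite place $v$, with residue field $\F_q$, put $\chi(v)=1,-1,0$ according
as $v$ is split, inert or ramified in $\ell$. If $\ell=k$, all places count as
split.

Assume that $\Gamma$ is maximal. Then it is the normalizer of the image of
$\Lambda=\G(k)\cap\prod_vP_v$, for a coherent collection of parahoric subgroups
$P_v$ \cite[Prop.~1.4]{BP}.

The fundamental group of $\bG$ has order $4$. It is an extension of a quotient
$\Z/2$ by a subgroup $\Z/2$, the subgroup being the fundamental group of $\SO$.
The group $\bG(k_v)$ acts on the local Dynkin diagram through the Kottwitz
homomorphism \cite[\S7]{Kottwitz}, which induces a surjection
$\xi_v\colon H^1(k_v,Z)\to\Omega_v$. Here $\Omega_v$ is the whole fundamental
group, the subgroup or the quotient, according as $\chi(v)=1,-1,0$. Let
$\Xi_v\subset\Omega_v$ be the stabilizer of the type of $P_v$. The groups
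$\bG(k_v)$ are connected at the real places. So by \cite[Prop.~2.9]{BP} the
quotient of $\Gamma$ by the image of $\Lambda$ is
\[
 A=\{a\in H^1(k,Z): a\text{ is trivial at the real places, }
 \xi_v(a)\in\Xi_v\text{ for all }v\}.
\]

Let $\D_k$ be the absolute discriminant of $k$, let $N$ be the norm of the
relative discriminant of $\ell|k$, and let $\omega_n=2\pi^r/(r-1)!$ be the volume
of the unit $n$-sphere. Prasad's formula \cite[Theorem~3.7]{Prasad} gives
\begin{equation}\label{eq:prasad}
 \vol(\Gamma\bs\Hy^n)=\frac{2\omega_n}{|A|}\,\D_k^{r^2-r/2}N^{r-1/2}C_r^{\,d}\,
 L_{\ell|k}(r)\prod_{j=1}^{r-1}\zeta_k(2j)\prod_v\lambda_v ,
\end{equation}
where $L_{k|k}=\zeta_k$, the factor $2$ accounts for $-1\in\Lambda$, and
\[
 C_r=\frac{(r-1)!}{(2\pi)^r}\prod_{j=1}^{r-1}\frac{(2j-1)!}{(2\pi)^{2j}},\qquad
 \lambda_v=\frac{|\mathcal M_v|'}{|M_v|'} .
\]
In the last formula $M_v$ is the reductive quotient of $P_v$, and $|\cdot|'$ is
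the part prime to $q$ of the number of $\F_q$-points. The group $\mathcal M_v$ is
$\SO^{\chi(v)}_{2r}$ if $\chi(v)\ne0$, and $\SO_{2r-1}$ if $\chi(v)=0$. Passing
to a smaller parahoric subgroup multiplies $\lambda_v$ by the index, which is at
least $3$. For $k=\Q$ the formula reads
\begin{equation}\label{eq:prasadQ}
 \vol(\Gamma\bs\Hy^n)=\frac{\beta_r}{|A|}\,\D_\ell^{\,r-1/2}\,L(r,\chi)\prod_p\lambda_p .
\end{equation}

We use the notation
\[
 R=\frac{r(r-1)}2,\qquad g(b)=\frac{b(2r-2b+1)}2,\qquad
 \eta(q)=\frac{\prod_{j\ge1}(1-q^{-2j})}{(1+q^{-1})(1+q^{-2})} .
\]
The function $\eta$ is increasing, with $\eta(2)>0.367$, $\eta(3)>0.591$ and
$\eta(5)>0.767$.

\begin{lemma}\label{lem:local}
\textup{(a)} Suppose that $D$ splits at $v$. Either $P_v$ is hyperspecial
(special, if $\chi(v)=0$), and then $\lambda_v=|\Xi_v|=1$, or $\lambda_v>4$.

\textup{(b)} Suppose that $D$ ramifies at $v$, and put $\epsilon=(-1)^r\chi(v)$.
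The maximal parahoric subgroups have reductive quotients of type
$\U_{r-b}(\F_q)\times\SO_b(\F_{q^2})$. If $\epsilon=0$, then $b$ takes all odd
values in $[0,r]$. Otherwise $b$ takes all even values except $0$ (for
$\epsilon=-1$) or $2$ (for $\epsilon=1$), and $\SO_b$ has sign $\epsilon$. If
$P_v$ lies in a maximal parahoric subgroup with invariant $b$, then
\begin{equation}\label{eq:local}
 \frac{\lambda_v}{1-\chi(v)q^{-r}}\ge
 \begin{cases}\eta(q)\,q^{R+g(b)}&\text{if }\chi(v)\ne0,\\
 \eta(q)\,q^{R+g(b)-(r-1/2)}&\text{if }\chi(v)=0.\end{cases}
\end{equation}

\textup{(c)} In case \textup{(b)}, if $\epsilon\ne1$ then $b$ determines the type
and $\Xi_v=\Omega_v$. If $\chi(v)=-1$ and $P_v$ is maximal with $b=0$, then
$\Xi_v$ is trivial. For maximal $P_v$ we have $\lambda_v=u(q)$ if $b\le1$, and
$\lambda_v=w(q)$ if $b=r$ and $\epsilon\ne1$.
\end{lemma}

\begin{proof}
We use the tables of \cite[\S4]{Tits}.

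(a) Let $P_v$ be maximal and not of the first kind. If $\chi(v)\ne0$, then $M_v$
has type $\SO^\pm_{2a}\times\SO^\pm_{2b}$ with $a+b=r$ and $1\le a\le b$. In terms
of Gaussian binomial coefficients,
\[
 \lambda_v=\binom ra_{q^2}\frac{(q^a\pm1)(q^b\pm1)}{q^r+\chi(v)}
 \ge\frac{q^{2ab}}3>4 .
\]
If $\chi(v)=0$, then $M_v$ has type $\SO_{2a+1}\times\SO_{2b+1}$ with $a+b=r-1$
and $a,b\ge1$, so $\lambda_v=\binom{r-1}{a}_{q^2}\ge5$. A proper parahoric
subgroup of a group of the first kind has index greater than $q^3$.

(b) If $\chi(v)\neq0$, the absolute local diagram is the affine diagram
$\mathrm D_r$. As $D$ ramifies, Frobenius exchanges its two ends. It has order $2$
if $\epsilon=1$ and order $4$ if $\epsilon=-1$. If $\chi(v)=0$, the diagram is the
chain $\mathrm{C\text{-}B}_{r-1}$ with $r$ nodes, and Frobenius reverses it.

A maximal parahoric subgroup is obtained by deleting one Frobenius orbit. The two
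outer pieces are exchanged and give $\SO_b(\F_{q^2})$. The inner piece, with the
central torus, gives $\U_{r-b}(\F_q)$. This is the stated list.

Now $\dim M_v=(r-b)^2+b(b-1)=r^2-2g(b)$. The groups $M_v$ and $\mathcal M_v$ have
the same absolute rank, so $\lambda_v$ is a rational function of $q$ of degree
$(\dim\mathcal M_v-\dim M_v)/2$. This is the exponent in \eqref{eq:local}. The
order of the unitary factor is at most $1+q^{-1}$ times its leading term, and that
of the orthogonal factor is at most $1+q^{-2}$ times its leading term. This
proves \eqref{eq:local}.

(c) If $\epsilon\ne1$, distinct orbits give distinct $b$, and $\Omega_v$ acts by
powers of Frobenius, so it preserves every type. If $\chi(v)=-1$ and $b=0$, then
$\Omega_v$ exchanges the two orbits of end nodes. The values of $\lambda_v$ follow
from the orders of the finite classical groups.
\end{proof}

For $r\ge4$, the bound \eqref{eq:local} gives
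$\lambda_v\ge\eta(2)(1-2^{-r})2^{(r-1)^2/2}>4$. Hence
\begin{equation}\label{eq:lambdaXi}
 \lambda_v\ge|\Xi_v|\qquad\text{for all $v$, if }r\ge4 .
\end{equation}

We turn to the group $A$. The sequence $1\to\mu_2\to Z\to\mu_2\to1$ gives an exact
sequence
\[
 \{\pm1\}\longrightarrow k^\times/k^{\times2}\xrightarrow{\ \iota\ }H^1(k,Z)
 \xrightarrow{\ \mu\ }k^\times/k^{\times2}.
\]
The first map sends $-1$ to $(-1)^r\delta$, and the image of $\mu$ consists of the
norms from $\ell$ \cite[\S13]{KMRT}. The maps $\iota$ and $\mu$ correspond to the
spinor norm and to the multiplier of a similitude. Functoriality of the Kottwitz
homomorphism gives the first two of the following facts. The third follows from
the signs of $(-1)^r\delta$.
\begin{itemize}
\item The image of $\xi_v(a)$ in the quotient $\Z/2$ is $v(\mu(a))\bmod2$.
\item If $\chi(v)\ne0$, then $\xi_v(\iota\theta)$ is $v(\theta)\bmod2$, in the
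subgroup $\Z/2$. If $\chi(v)=0$, it is trivial.
\item At the first real place, $a$ is trivial if and only if $\mu(a)>0$. At the
other real places, $\iota\theta$ is trivial if and only if $\theta>0$.
\end{itemize}

\begin{lemma}\label{lem:index}
Let $h^+$ be the narrow class number of $k$, and $t$ the number of finite places
ramified in $\ell$. Then $|A|\le(h^+)^2\,2^t\prod_v|\Xi_v|$.
\end{lemma}

\begin{proof}
It suffices to count the $a\in A$ killed by all $\xi_v$. For these, $\mu(a)$ is
totally positive and has even valuation everywhere. There are at most $h^+$ such
square classes. If $\mu(a)=1$, then $a=\iota\theta$. After multiplying by
$(-1)^r\delta$ if necessary, $\theta$ is totally positive. Its valuation is even
at the unramified places, which leaves at most $2^th^+$ classes.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

For a lattice $\Gamma$ we put $W=\vol(\Gamma\bs\Hy^n)/(6^R\beta_r)$. Let $W_r$ be
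the value of $W$ for $\Gamma_n$.

\subsection{The volume of $\Gamma_n$}\label{sec:exact}

For $\Gamma_n$ we have $\Xi_p=\Omega_p$ at $p=2,3$, and $\Xi_p=1$ at the other
primes. The kernel of $\mu$ on $A$ is therefore
$\langle-1,2,3\rangle/\langle-3\rangle$, of order $4$.

The image of $\mu$ consists of the positive norms from $\ell_n$ in
$\langle2,3\rangle$. Indeed, any lift of such a norm can be corrected by some
$\iota\theta$ so that $\xi_p$ vanishes on it for all $p\ge5$. These norms are
$\{1,6\}$ for $\Q(\sqrt3)$ and $\{1,3\}$ for $\Q(\sqrt{-3})$. Thus $|A|=8$, and
\eqref{eq:prasadQ} with Lemma~\ref{lem:local}(c) gives \eqref{eq:odd} and
\eqref{eq:even}.

Put $E_r=2^{r-1/2}6^{r/2}$ for $r$ odd and $E_r=3^{r-1/2}2^{r/2}$ for $r$ even.
For $r\ge6$ the quotients of $w(2)$, $w(3)$, $u(3)$ by their leading terms are
less than $0.7376$, $0.8877$, $0.7202$, and the two $L$-values are less than $1$.
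Hence, for $r\ge6$,
\begin{equation}\label{eq:target}
 W_r<E_r/12\ \ (r\text{ odd}),\qquad W_r<E_r/15\ \ (r\text{ even}),\qquad
 W_r<4.9^r/16 .
\end{equation}

\subsection{Fields other than $\Q$}

Let $\Gamma$ be maximal, with $d\ge2$ and $r\ge7$. We have $2^t\le N$ and
$\prod_{j\ge1}\zeta(2j)<1.83$, and the Euler product in \eqref{eq:prasad} exceeds
$1$. So \eqref{eq:lambdaXi} and Lemma~\ref{lem:index} give
\begin{equation}\label{eq:otherfields}
 6^RW\ge\frac{\D_k^{r^2-r/2}\,N^{r-3/2}\,C_r^{\,d-1}}{1.83\,(h^+)^2}.
\end{equation}

If $k=\Q(\sqrt5)$, then $h^+=1$ and $\ell$ is a quartic field with exactly two
real places. Such a field has absolute discriminant at least $275$, so $N\ge11$.
Hence $6^RW\ge5^{r^2-r/2}11^{r-3/2}C_r/1.83$.

For any other $k$ we have $\D_k\ge2.72^d$. This is clear for $d=2$, and follows
from Minkowski's bound for $d\ge3$. Every ideal class contains an ideal of norm at
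most $x=d!\,d^{-d}\sqrt{\D_k}$, and there are at most $x^2\zeta(2)^d$ such ideals.
So $h^+\le2^{d-1}x^2\zeta(2)^d\le1.4\,\D_k$. With $X=2.72^{r^2-r/2-2}C_r$,
inequality \eqref{eq:otherfields} gives $6^RW\ge X^d/(3.6\,C_r)$. If $X\ge1$, this
is at least $X^2/(3.6\,C_r)$.

For $r=7$ we have $C_7=2.93\ldots\cdot10^{-17}$ and $X>234$. Both lower bounds for
$6^RW$ then exceed $5\cdot10^{20}$, while $6^R\cdot4.9^r/16<10^{20}$. For $r\ge7$
we have $C_{r+1}/C_r>1/25$. So when $r$ increases by one, $X$ increases and both
lower bounds are multiplied by more than $25^{r-1}$, whereas $6^R\cdot4.9^r/16$ is
multiplied by $4.9\cdot6^r$. By \eqref{eq:target}, $W>W_r$ for all $r\ge7$.

\subsection{The field $\Q$}\label{sec:Q}

Let $\Gamma$ be maximal and cocompact, with $k=\Q$. For the moment $r\ge3$ is
arbitrary. The algebra $D$ is not split, since an indefinite rational quadratic
form in $n+1\ge6$ variables is isotropic. Its reduced discriminant $m$ therefore
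has at least two prime factors. The field $\ell$ is imaginary for $r$ even, and is
real or equal to $\Q$ for $r$ odd.

For $p\mid m$, let $b_p$ be the invariant of a maximal parahoric subgroup
containing $P_p$. Since $g$ is concave, Lemma~\ref{lem:local} gives the following
two smallest values of $g(b_p)$:
\[
\begin{array}{l|l|l}
 &\text{smallest}&\text{next}\\ \hline
 \chi(p)=0,\ r\text{ odd}&g(r)=r/2&r-1/2\\
 \chi(p)=0,\ r\text{ even}&g(1)=r-1/2&\ge3(r-1)/2\\
 \chi(p)=-1,\ r\text{ odd}&g(0)=0&\ge3(r-1)/2\\
 \chi(p)=-1,\ r\text{ even}&g(r)=r/2&2r-3
\end{array}
\]
For $\chi(p)=1$ we have $g(b_p)\ge3(r-1)/2$ if $r$ is odd, and $g(b_p)\ge0$ if $r$
is even.

Let $s$ be the number of primes that divide $\D_\ell$ but not $m$, and put
\[
 E=2^{-s}\Bigl(\frac{\D_\ell}{\gcd(\D_\ell,m)}\Bigr)^{r-1/2}\prod_{p\mid m}p^{g(b_p)} .
\]
Each prime $p\mid m$ contributes at most $4$ to the bound of
Lemma~\ref{lem:index}, since $|\Omega_p|=2$ when $p$ ramifies in $\ell$. So
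\eqref{eq:prasadQ} and Lemma~\ref{lem:local} give
\[
 6^RW\ge E\,\prod_{p\mid m}\frac{\eta(p)\,p^R}4\,\prod_{p\nmid m}(1+p^{-r})^{-1}.
\]
The last product exceeds $0.987$ if $m=6$, and $0.84$ in any case. The terms of
the first product increase with $p$ and exceed $1$ for $p\ge3$. Therefore
\begin{equation}\label{eq:WE}
 W\ge E/75\quad(m=6),\qquad W\ge(5/3)^RE/75\quad(m\ne6).
\end{equation}

\emph{The case $m\ne6$.} Every prime contributes a factor at least $1$ to $E$, and
some prime contributes at least $3^{r/2}$. If $\ell=\Q$, take an odd prime dividing
$m$. Otherwise take a prime ramified in $\ell$, recalling that an even $\D_\ell$
is divisible by $4$. Thus
\begin{equation}\label{eq:mnot6}
 W\ge(5/3)^R\,3^{r/2}/75 .
\end{equation}
The right side exceeds $765>E_6/15$ for $r=6$, and exceeds $4.9^r/16$ for $r\ge7$.
So $W>W_r$ for $r\ge6$.

\emph{The case $m=6$.} We obtain the following lower bounds for $E$, valid for
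$r\ge3$. The last column bounds $E/E_r$ from below for $r\ge6$. It is computed at
$r=6$ or $r=7$, since each ratio is non-decreasing in $r$.
\begin{equation}\label{eq:table}
\begin{array}{l|l|l|l}
 &\D_\ell&E\ge{}&E/E_r\ge{}\\ \hline
 r\text{ even}&3&E_r&1\\
 &4&4^{r-1/2}\,3^{r/2}&16\\
 &\ge7&7^{r-1/2}/2&6.5\\ \hline
 r\text{ odd}&1&6^{3(r-1)/2}&200\\
 &5&5^{r-1/2}/2&0.36\\
 &8&4^{r-1/2}\,2^{r/2}&1.9\\
 &12&E_r&1\\
 &\ge13&9.7^{r-1/2}/2&27
\end{array}
\end{equation}
For the two infinite families we used $E\ge2^{-s}y^{r-1/2}$. Here $y=\D_\ell\ge7$
for $r$ even, and $y=\D_\ell/\sqrt{\gcd(\D_\ell,6)}\ge9.7$ for $r$ odd. When
$s\ge2$ we also have $y\ge7\cdot5^{s-1}$, which absorbs the extra powers of $2$.

Now let $r\ge6$ and suppose that $W\le W_r$. By \eqref{eq:target} and
\eqref{eq:WE}, the ratio $E/E_r$ is less than $5$ for $r$ even, and less than
$6.25$ for $r$ odd. This leaves $\D_\ell\in\{3,5,8,12\}$.

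Suppose that $\D_\ell$ is $5$ or $8$. An inert prime $p\in\{2,3\}$ with $b_p\ne0$
would multiply the bound for $E$ by at least $2^9$. So $b_p=0$ at these primes,
and then $\lambda_p/|\Xi_p|\ge u(p)$ by Lemma~\ref{lem:local}(c), whether or not
$P_p$ is maximal. In particular they do not need the divisor $4$ used in
\eqref{eq:WE}.

For $\D_\ell=8$ the prime $3$ is inert, and we get
$W\ge4\cdot1.9\,E_r/75>E_r/12$. For $\D_\ell=5$ both primes are inert, and
\[
 W\ge\frac{5^{r-1/2}L(r,\chi_5)\,u(2)\,u(3)}{2\cdot6^R}
 \ge\tfrac12\cdot0.99\cdot0.56\cdot0.71\cdot5^{r-1/2}>E_r/12 .
\]
Both cases contradict \eqref{eq:target}. Hence $\ell=\ell_n$.

The pair $(b_2,b_3)$ must be that of $\Gamma_n$, namely $(r,r)$ for $r$ odd and
$(r,1)$ for $r$ even. Indeed, any other pair multiplies $E$ by at least
$2^{(r-1)/2}\ge8$ for $r$ odd, and by at least $3^{r/2-1}\ge9$ for $r$ even.

The count in \S\ref{sec:exact} now gives $|A|\le8\prod_{p\ge5}|\Xi_p|$. By
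\eqref{eq:prasadQ} and Lemma~\ref{lem:local}(a) we conclude that $W\ge W_r$.
Equality holds only if $P_2$ and $P_3$ are maximal and $P_p$ is hyperspecial for
all $p\ge5$.

\subsection{Uniqueness}\label{sec:unique}

In the case of equality, $\G$ and $\G_n$ are inner twists of the same quasi-split
group $\G^*$. Their classes in $H^1(\Q_v,\bG^*)$ agree at every place:
\begin{itemize}
\item At $p\ge5$ both classes are trivial.
\item At $2$ and $3$ there is only one non-trivial class, because
$\ell_n\otimes\Q_p$ is a field.
\item At the real place only one class gives $\Spin(n,1)$, because this group has
an outer automorphism defined over $\R$.
\end{itemize}
By the Hasse principle for adjoint groups \cite[Ch.~6]{PR}, $\G\cong\G_n$.

It remains to show that any two collections $(P_p)$ as above are conjugate under
$\bG(\Q)$. Their types at $2$ and $3$ agree and are preserved by $\bG(\Q)$. For
$p\ge5$, the group $\Omega_p$ is transitive on the hyperspecial types.

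The image of $\bG(\Q)$ in $H^1(\Q,Z)$ consists of the classes that are trivial at
the real place, and these classes map onto $\bigoplus_{p\ge5}\Omega_p$. Indeed,
$\iota(p)$ generates the subgroup $\Z/2$ at $p$. If $p$ splits in $\ell_n$, then
$p$ or $2p$ is a norm, since $\ell_n$ has class number one and $1+\sqrt3$ has norm
$-2$; this gives the quotient $\Z/2$ at $p$. So we can make all the types agree,
and strong approximation then makes the two collections conjugate. This completes
the proof of Theorem~\ref{thm:main}. \qed

\begin{cor}\label{cor:nonorientable}
For odd $n\ge13$, the smallest volume of a compact arithmetic hyperbolic
$n$-orbifold, orientable or not, is $\nu(n)/2$.
\end{cor}

\begin{proof}
The lower bound follows by passing to the orientation cover. The matrix
$\operatorname{diag}(1+i,\dots,1+i,\,i+ij)$ multiplies $h$ by $2$ and has reduced
norm $-2^r$. So it is an improper similitude, and it reverses the orientation of
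$\Hy^n$. By \S\ref{sec:unique}, its product with a suitable element of $\bG(\Q)$
normalizes $\Gamma_n$.
\end{proof}

\section{Comparison with the non-compact case}\label{sec:compare}

For $n\equiv3\bmod4$, the groups $\Gamma_n$ and $\Delta_n$ have the same
discriminant field. The ratio of their covolumes is the integer $w(2)u(3)/4$. For
all odd $n$ the ratio is $6^{n^2/8+O(n)}$.

Stirling's formula gives $\log\beta_r\sim\frac14n^2\log n$, whereas
$\log\nu_0(n)\sim\frac12n^2\log n$. So the correction to \eqref{eq:nu0} changes
the order of growth, and this persists for manifolds.

\begin{cor}
Let $V(n)$ be the smallest volume of a compact arithmetic hyperbolic $n$-manifold.
As $n\to\infty$ through odd values, $\log V(n)\sim\frac14n^2\log n$. In
particular, $V(n)<\nu_0(n)$ for all large odd $n$.
\end{cor}

\begin{proof}
The lower bound follows from Corollary~\ref{cor:nonorientable}. For the upper
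bound, replace $P_2$ and $P_3$ by their pro-unipotent radicals. An element of
finite order in the resulting subgroup of $\G_n(\Q)$ has order both a power of $2$
and a power of $3$. So this subgroup is torsion-free. Its image has index at most
$8\,|M_2(\F_2)|\,|M_3(\F_3)|=e^{O(n^2)}$ in $\Gamma_n$.
\end{proof}

Belolipetsky and Emery conjecture that, for $n\ne3$, some non-compact hyperbolic
$n$-manifold is smaller than every compact one. They state this as a theorem for
arithmetic manifolds with $n\ge30$ \cite{BE2}. Our results do not contradict that
statement. However, lower bounds derived from \eqref{eq:nu0} do not apply to the
compact manifolds defined over $\Q$, and we do not settle the conjecture for them.

\section{The remaining odd dimensions}\label{sec:low}

\begin{prop}
For $n=5,7,9,11$, every compact orientable arithmetic hyperbolic $n$-orbifold
defined over $\Q$ has volume greater than $\nu_0(n)$.
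\end{prop}

\begin{proof}
For $r=3,4,5,6$, formula \eqref{eq:nu0} shows that $\nu_0(n)/(6^R\beta_r)$ is less
than $0.09$, $0.14$, $1.4$, $125$ respectively. For a group that is not
trialitarian, \eqref{eq:WE}, \eqref{eq:mnot6} and \eqref{eq:table} give $W>0.3$,
$2.4$, $9$ for $r=3,4,5$. For $r=6$ we proved in \S\ref{sec:Q} that $W\ge W_6$,
and $W_6>219$.

Now let $n=7$ and let $\G$ be trialitarian over $\Q$. It is attached to a cubic
field $\ell$ with one complex place, and $Z(\Q)$ is trivial. Prasad's formula
becomes
\[
 \vol(\Gamma\bs\Hy^7)=\frac{\omega_7\,C_4\,\D_\ell^{7/2}}{|A|}\prod_pe_p ,
\]
where $e_p$ is the local factor of $P_p$ and $\omega_7C_4>2.37\cdot10^{-8}$.

We claim that $e_p\ge(1+p^{-2})|\Xi_p|$. If $\ell\otimes\Q_p$ is not a field, this
follows from \eqref{eq:lambdaXi}. If it is a field, then $\Omega_p$ is trivial and
$e_p$ is smallest for a special parahoric subgroup \cite[\S2.10]{Prasad}. The
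reductive quotient of the latter is ${}^3\mathrm D_4$ or $\mathrm G_2$, and the
claim follows from the orders of these groups. Note that
$\prod_p(1+p^{-2})>3/2$.

The group $H^1(\Q,Z)$ consists of the classes in $\ell^\times/\ell^{\times2}$ whose
norm is a square. A class killed by all $\xi_p$ has even valuation at every prime
of $\ell$. The unit rank is one and $-1$ has norm $-1$, so there are at most
$2h_\ell$ such classes, where $h_\ell$ is the class number. Hence
\[
 \vol(\Gamma\bs\Hy^7)\ge1.77\cdot10^{-8}\,\D_\ell^{7/2}/h_\ell .
\]
We have $\D_\ell\ge23$. Minkowski's bound gives $h_\ell=1$ for $\D_\ell<50$, and
$h_\ell\le0.36\,\D_\ell$ in general. In both ranges the volume exceeds
$8\cdot10^{-4}$, whereas $\nu_0(7)<5.6\cdot10^{-4}$.
\end{proof}

So in these four dimensions the orbifolds defined over $\Q$ do not change the
answer given in \cite{BE}. We have not repeated the analysis of the other fields
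carried out there for $n\le11$.

\end{document}
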